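\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\Alph{equation}}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\bar{\Q}}
\newcommand{\Ql}{\bar{\Q}_\ell}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\IH}{\mathrm{IH}}
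\newcommand{\HH}{\mathrm{H}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Fr}{\mathrm{Fr}}

\title{On the semisimplicity of Frobenius for PEL Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a PEL Shimura variety of type A or C, with arbitrary level and coefficients. We prove that, for a set of primes $p$ of positive density, Frobenius acts semisimply on its whole $\ell$-adic intersection cohomology for every $\ell\neq p$. For the moduli space of principally polarized abelian varieties of any dimension, this set has density one. At every split prime of good reduction, we bound the Jordan blocks of Frobenius in terms of Satake parameters.
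\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Frobenius is expected to act semisimply on the cohomology of a smooth projective variety over a finite field, and more generally on the intersection cohomology of a projective variety. This conjecture of Grothendieck, Serre and Tate is the part of the strong Tate conjecture that does not concern the existence of cycles \cite{Tate}. It is known for abelian varieties, for K3 surfaces, and for varieties whose motives are built from these. Let $X$ be a PEL Shimura variety of type A or C, let $X^*$ be its minimal compactification and let $\cV_\xi$ be an automorphic local system. We study the conjecture for
$$\IH^\bullet(X^*\otimes\bar\F_p,\cV_\xi).$$

The simplest case is that of modular curves. By the congruence relation of Eichler and Shimura, Frobenius satisfies a quadratic equation on each Hecke eigenspace, so it is semisimple when the two roots differ. Coleman and Edixhoven showed that, conversely, semisimplicity of the crystalline Frobenius forces the roots to differ \cite{CE}. For Hilbert modular varieties one can argue in the same way with the partial Frobenius maps. Nekov\'a\v{r} used them to prove that the global Galois action is semisimple \cite{Nek}.

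In higher rank, Frobenius is a root of the Hecke polynomial of the minuscule representation attached to $X$. This is due to Faltings and Chai for Siegel varieties \cite{FC} and to Wedhorn for PEL varieties at split primes \cite{Wed}. It has since been widely extended \cite{Moo,Lee1,DHKZ}, in particular to intersection cohomology \cite{CHZ}. Fayad and Nekov\'a\v{r} \cite{FN}, and then Lee \cite{Lee2}, deduced from such relations that certain automorphic summands of the cohomology are semisimple Galois modules. They impose conditions of irreducibility and conditions on Hodge--Tate weights. The congruence relation alone cannot treat all summands, because the Hecke polynomial may have a multiple root at \emph{every} prime. This happens in genus $3$ for forms of type $\mathrm G_2$, since zero is a double weight of the spin representation restricted to $\mathrm G_2$.

In this article we treat the whole intersection cohomology, with no condition on the automorphic representations that occur in it. We show that the multiple roots of the Hecke polynomial are harmless: Jordan blocks can appear only when the Satake parameter is fixed by a nontrivial element of the Weyl group (Theorem \ref{jordan}). We deduce that there is a number field $L$ with the following property (Theorem \ref{main}). \emph{For all primes $p$ that split completely in $L$, outside a set of density zero, Frobenius at $p$ is semisimple in every degree and for every $\ell\neq p$.} For the moduli space $\mathcal A_g$ we can take $L=\Q$, whatever $g$ and $\xi$. When $X$ is compact, this gives the conjecture in its classical form at these primes, for $X$ and for its Kuga families, and also in crystalline cohomology for $X$. We do not prove the conjecture at all primes, nor the semisimplicity of the global Galois action (Remark \ref{limits}).

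The argument is as follows. Let $G$ be the group of $X$ and let $M$ be the centralizer of the Hodge cocharacter. The spherical Hecke algebra $\cH(M)$ acts by correspondences on the ordinary locus modulo $p$, and it contains both Frobenius and the spherical Hecke algebra $\cH(G)$. The congruence relation retains only the subalgebra that these generate. We keep all of $\cH(M)$, which has the advantage of being \'etale over $\cH(G)$ at every regular parameter. Now $\cH(G)$ acts semisimply on intersection cohomology, by the theory of automorphic forms. So $\cH(M)$ acts semisimply at regular parameters, provided that it acts at all.

The geometric work consists in constructing this action. The correspondences are not finite outside the ordinary locus, and they meet the singular boundary of $X^*$. In Section \ref{s:small} we give a condition on dimensions under which a correspondence of the intersection complex is determined by, and can be freely prescribed at, generic points. After some reminders in Sections \ref{s:pel} and \ref{s:ord}, we check this condition at the boundary in Section \ref{s:bord}. In Section \ref{s:action} we build the action and compare it with characteristic zero by means of nearby cycles. Section \ref{s:reg} shows that regular parameters are frequent. It is the only place where we use the Galois representations attached to automorphic forms.

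\section{Intermediate extension and small correspondences}\label{s:small}

The notation of this section is its own. Let $k$ be an algebraically closed field in which $\ell$ is invertible. We omit Tate twists. Let $Y$ be a proper $k$-scheme with a finite stratification by smooth equidimensional subschemes. We assume that one stratum $j:X\hookrightarrow Y$ is open and dense, of dimension $d$, and we call the others boundary strata. Let $\cV$ be a lisse $\Ql$-sheaf on $X$, let $P=j_{!*}\cV[d]$, and let $DP$ be its Verdier dual. We assume that $P$ and $DP$ have lisse cohomology sheaves on each stratum. For a boundary stratum $S$ we then have \cite[2.1.9]{BBD}
\begin{equation}\label{stalk}
\cH^i(P|_S)=\cH^i(DP|_S)=0\qquad\text{for } i\geq-\dim S.
\end{equation}

For a closed subset $R$ of $Y\times Y$, with projections $p_1$ and $p_2$, put
$$\Corr(R)=\Hom(p_1^*P,\,p_2^!P).$$
An element of $\Corr(R)$ acts on $\HH^\bullet(Y,P)$, by pullback along $p_1$ followed by pushforward along $p_2$. Let $R'$ be a second closed subset, and let $R*R'$ be the image of $R\times_YR'$ in $Y\times Y$. There is a composition map $\Corr(R)\times\Corr(R')\to\Corr(R*R')$, compatible with the action on cohomology.

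\begin{definition}\label{small}
The closed subset $R$ is \emph{small} if it satisfies the following conditions.
\begin{enumerate}
\item It is contained in the union of $X\times X$ and $(Y\setminus X)\times(Y\setminus X)$.
\item For all boundary strata $S$ and $S'$, we have $2\dim\bigl(R\cap(S\times S')\bigr)\leq\dim S+\dim S'$.
\item We have $\dim R\leq d$, and both projections are generically finite on each irreducible component of dimension $d$.
\end{enumerate}
\end{definition}

Fix an algebraically closed extension $\Omega$ of $k$ of infinite transcendence degree. Call $x\in X(\Omega)$ generic if it lies over a generic point of $X$. Suppose that $R$ is small and that $(x,y)\in R(\Omega)$. By (iii), $x$ is generic if and only if $y$ is, and this happens exactly when $(x,y)$ lies over the generic point of a component of dimension $d$. A \emph{generic matrix} on $R$ is an $\mathrm{Aut}(\Omega/k)$-equivariant family of linear maps
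$$u(x,y):\cV_x\longrightarrow\cV_y$$
indexed by these pairs. Each row and each column has finitely many entries.

Near the generic point of a component of dimension $d$, the map $p_2$ is a universal homeomorphism followed by an \'etale map. There we identify $p_2^!$ with $p_2^*$, in such a way that the counit is the sum over geometric fibres. Every element of $\Corr(R)$ thus has a generic matrix.

\begin{proposition}\label{unique}
If $R$ is small, taking the generic matrix is a bijection from $\Corr(R)$ onto the space of generic matrices on $R$. If $R$, $R'$ and $R*R'$ are small, the composite of $u\in\Corr(R)$ and $u'\in\Corr(R')$ has the matrix
$$(x,z)\longmapsto\sum_y u'(y,z)\circ u(x,y).$$
\end{proposition}

\begin{proof}
Put $Q=p_1^*P\otimes p_2^*DP$. For any open subset $R^\circ$ of $R$, Verdier duality gives
$$\Hom_{R^\circ}(p_1^*P,p_2^!P)=\HH^0_c(R^\circ,Q)^\vee.$$
Take $R^\circ\subset R\cap(X\times X)$ with complement $R\setminus R^\circ$ of dimension less than $d$. We claim that
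$$\HH^i_c(R\setminus R^\circ,Q)=0\qquad\text{for }i\geq-1.$$
It suffices to check this on the pieces cut out by the strata. On the piece inside $X\times X$, the complex $Q$ sits in degree $-2d$ and the dimension is at most $d-1$. On $R\cap(S\times S')$, with $S$ and $S'$ boundary strata, it sits in degrees at most $-\dim S-\dim S'-2$ by \eqref{stalk}, and we apply (ii). In both cases the cohomology with compact support lies in degrees at most $-2$. By (i) there is no other piece.

It follows that $\HH^0_c(R^\circ,Q)=\HH^0(R,Q)$, so restriction from $R$ to $R^\circ$ is bijective on correspondences. Passing to the limit over $R^\circ$ gives the first assertion.

For the second, localize at the generic points of $X$. By (iii), the three supports become finite over these points for both projections. Pullback is then restriction of stalks and pushforward is summation over fibres, which gives the formula.
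\end{proof}

\begin{remark}
This count of dimensions is the one used for convolution algebras of semismall maps \cite[ch.~8]{CG}. The extension of \emph{finite} correspondences to intersection complexes is treated by Morel \cite[\S5]{Mor}.
\end{remark}

\section{Compactifications of PEL Shimura varieties}\label{s:pel}

\subsection{Shimura varieties}
Let $B$ be a simple $\Q$-algebra with a positive involution. Let $F$ be its centre and $F_0\subset F$ the fixed field of the involution. Let $\cO\subset B$ be a stable order and let $\Lambda$ be a PEL-type $\cO$-lattice of type A or C \cite{Kot,Lan}. We write $G$ for its group of similitudes and $E$ for its reflex field. Fix $N\geq3$. Let $X$ be the moduli space over $E$ of polarized abelian varieties with $\cO$-action of this type and principal level $N$. Let $d$ be its dimension.

We call a prime $p$ \emph{split} if it splits completely in $F$ and does not divide $2N\,\mathrm{disc}(\cO)\,[\Lambda^\vee:\Lambda]$. Then $\cO\otimes\Z_p$ is a product of matrix algebras over $\Z_p$, the group $G_{\Z_p}$ is split reductive, and $p$ splits completely in $E$. Choose any place of $E$ above $p$. The moduli problem gives a smooth model $\cX$ of $X$ over $\Z_p$. From now on $k=\bar\F_p$.

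\subsection{Compactifications}\label{compact}
We use the following facts from \cite[th.~6.4.1.1 and 7.2.4.1]{Lan}, which are due to Faltings and Chai in the Siegel case. The scheme $\cX$ has a projective minimal compactification $j:\cX\hookrightarrow\cX^*$. Each stratum of $\cX^*$ is a smooth PEL moduli space for the same order $\cO$ and a subquotient of $\Lambda$, possibly zero, for which $p$ is again split. So every geometric point $x$ of $\cX^*$ defines an abelian variety $A_x$ with an $\cO$-action and a polarization $\lambda_x$ of degree prime to $p$. If a point of $\cX$ over a discretely valued field has semi-abelian reduction and specializes to $x$, then $A_x$ is the abelian part of this reduction.

There is also a smooth toroidal compactification $\bar\cX$, whose boundary is a relative divisor with normal crossings, and a proper map $\varpi:\bar\cX\to\cX^*$. Each stratum of $\bar\cX$ maps smoothly to a stratum of $\cX^*$.

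\subsection{Coefficient systems}
Let $\xi$ be an irreducible algebraic representation of $G$ over $\C$. For $\ell\neq p$, choose any isomorphism $\C\simeq\Ql$. The tower of level structures at $\ell$ turns $\xi$ into a pure lisse sheaf $\cV_\xi$ on $\cX$. On each fibre of $\cX^*$ we put $P_\xi=j_{!*}\cV_\xi[d]$.

\begin{lemma}\label{lisse}
The complexes $P_\xi$ and $DP_\xi$ have lisse cohomology sheaves on each stratum of $\cX^*_k$.
\end{lemma}

\begin{proof}
This is well known, and we recall the reason. Since $DP_\xi=P_{\xi^\vee}$, we need only consider $P_\xi$. Let $\bar P$ be the intermediate extension of $\cV_\xi[d]$ to $\bar\cX_k$. By Abhyankar's lemma $\cV_\xi$ is tame along the boundary, so the cohomology sheaves of $\bar P$ are lisse and tame on each toroidal stratum. A toroidal stratum above a stratum $S$ of $\cX_k^*$ is the complement of a relative divisor with normal crossings in a smooth proper $S$-space. Hence $R\varpi_*\bar P$ has lisse cohomology sheaves on $S$ \cite[Th.~finitude, appendice]{SGA}. By the decomposition theorem, $P_\xi$ is a direct summand of $R\varpi_*\bar P$.
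\end{proof}

The next statement is proved by Stroh for Siegel varieties \cite[\S4]{Str} and by Lan and Stroh in general \cite[\S4]{LS}. We need only the case of good reduction.

\begin{proposition}\label{nearby}
The nearby cycles of the complex $P_\xi$ of the generic fibre are canonically isomorphic to the complex $P_\xi$ of the special fibre, with trivial action of inertia. In particular there is a Galois-equivariant isomorphism
$$\IH^i(X^*\otimes\Qb_p,\cV_\xi)\simeq\IH^i(\cX^*_k,\cV_\xi).$$
\end{proposition}

We denote this space by $\IH^i$. If $K\subset G(\hat\Z)$ is a subgroup containing the principal congruence subgroup of level $N$, we denote its $K$-invariants by $\IH^i_K$. Every level is obtained in this way, for suitable $\Lambda$ and $N$.

\subsection{Automorphic decomposition}
The variety $X_\C$ is a finite union of copies of the Shimura variety of $G$ \cite[\S8]{Kot}. Zucker's conjecture, proved by Looijenga and by Saper and Stern \cite{Loo,SS}, together with the theorem of Borel and Casselman \cite{BC}, gives a decomposition
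\begin{equation}\label{zucker}
\IH^i_K\simeq\bigoplus_{\pi\in\Pi}U^i_\pi\otimes\pi_f^K ,
\end{equation}
in which the Hecke operators act on the second factors. Here $\Pi=\Pi(K,\xi)$ is a finite set of discrete automorphic representations of $G(\A)$ with the infinitesimal character of $\xi^\vee$. It depends neither on $p$ nor on $\ell$. For split $p$, the spherical Hecke algebra at $p$ acts on each summand through the character given by the Satake parameter $t_p(\pi)$. In particular, it acts semisimply.

\section{Isogenies on the ordinary locus}\label{s:ord}

Let $p$ be split. A \emph{$p$-isogeny of multiplier $p^n$} from $(A,\lambda)$ to $(A',\lambda')$ is an $\cO$-linear isogeny $f$ of degree a power of $p$ such that $f^\vee\lambda'f=p^n\lambda$. It transports level structures prime to $p$. Let $I_n$ be the $\Z_p$-scheme of $p$-isogenies of multiplier $p^n$ between points of $\cX$ that respect the level structures. The source and target maps $a,b:I_n\to\cX$ are proper. Transport of level structures at $\ell$ gives an isomorphism
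$$f^*:b^*\cV_\xi\longrightarrow a^*\cV_\xi,$$
compatible with composition of isogenies.

Let $I_n^\ord\subset I_n\otimes\F_p$ be the ordinary locus. It is finite and flat over the ordinary locus of $\cX\otimes\F_p$ for both $a$ and $b$. Let $Z^\ord$ be the $\Q$-vector space of $d$-dimensional cycles on $\coprod_nI^\ord_n$. It is an algebra: one multiplies two cycles by pushing their fibre product forward along the composition map. Concretely, the fibre of a cycle under $a$ over a generic $y\in\cX(\Omega)$ is a formal linear combination of isogenies with source $y$, in which points are counted with their lengths. The product composes the isogenies and multiplies their coefficients.

Let $\mu$ be the Hodge cocharacter, chosen with values in a split maximal torus of $G_{\Z_p}$, and let $M$ be its centralizer. Let $\cH(G)$ and $\cH(M)$ be the spherical Hecke algebras at $p$, with rational coefficients. Let
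$$\mathsf S:\cH(G)\longrightarrow\cH(M)$$
be the unnormalized Satake map. Let $\cH^+(G)$ and $\cH^+(M)$ be the subalgebras of functions supported on endomorphisms of $\Lambda\otimes\Z_p$. A function $\phi\in\cH^+(G)$ defines a Hecke cycle $h(\phi)$ on $\coprod_n I_n\otimes\Q_p$. We let it act on cohomology by pullback along $b$ and trace along $a$.

The following theorem is due to Faltings and Chai \cite[VII.4]{FC} in the Siegel case and to Wedhorn \cite{Wed} in general. See also \cite[\S4.2]{Moo}.

\begin{theorem}[Faltings--Chai, Wedhorn]\label{fcw}
Let $p$ be split.
\begin{enumerate}
\item The ordinary locus is dense in $I_n\otimes\F_p$ for every $n\geq0$. So this scheme has dimension at most $d$, and its non-ordinary locus has dimension less than $d$.
\item There is a homomorphism of algebras $\bar h:\cH^+(M)\to Z^\ord$ such that, for $\phi\in\cH^+(G)$, the cycle $\bar h(\mathsf S\phi)$ is the specialization of $h(\phi)$ restricted to the ordinary locus.
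\item The cycle of Frobenius isogenies $A\to A^{(p)}$ is in the image of $\bar h$.
\end{enumerate}
\end{theorem}

\begin{remark}
Conventions in the literature differ by the sign of $\mu$ and by the inversion of Satake parameters; see \cite[appendix]{Nek}. None of our statements is affected by these changes.
\end{remark}

\section{Isogenies at the boundary}\label{s:bord}

We do not need to compactify $I_n$. It is enough to control the closure of its image in $\cX^*\times\cX^*$.

\begin{definition}
Let $\cR_n$ be the set of points of $\cX^*_k\times\cX^*_k$ lying under a geometric point $(x,y)$ for which there is a $p$-isogeny $A_y\to A_x$ of multiplier $p^n$. We impose no condition on level structures. A closed subset of $\cX_k^*\times\cX_k^*$ is \emph{bounded} if it lies in a finite union of sets $\cR_n$.
\end{definition}

If $R$ and $R'$ are bounded, then so is $R*R'$, because isogenies compose. The relation $\cR_n$ is symmetric. Indeed, the polarizations have degree prime to $p$, so $p^nf^{-1}$ is a $p$-isogeny of multiplier $p^n$ whenever $f$ is.

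\begin{lemma}\label{closure}
The closure of the image of $(b,a):I_n\to\cX^*\times_{\Z_p}\cX^*$ has bounded geometric special fibre.
\end{lemma}

\begin{proof}
Let $(x,y)$ be a geometric point of this special fibre. It is the specialization of a point $f:A\to A'$ of $I_n$ over a discretely valued field. After a finite extension, $A$ and $A'$ have semi-abelian reduction. The maps $f$ and $p^nf^{-1}$, their duals, the polarizations and the $\cO$-actions extend to the semi-abelian models. They induce maps on the abelian parts of the special fibres, and passage to abelian parts commutes with duality \cite[II.1--2]{FC}. By \ref{compact}, we obtain a $p$-isogeny $A_y\to A_x$ of multiplier $p^n$.
\end{proof}

\begin{proposition}\label{bounded}
Every bounded closed subset of $\cX_k^*\times\cX_k^*$ is small.
\end{proposition}

\begin{proof}
Isogenous abelian varieties have the same dimension. This gives condition (i) of Definition \ref{small}.

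Let $S$ and $S'$ be two strata, possibly equal to the open one. Let $(x,y)\in\cR_n\cap(S'\times S)$, and let $f:A_y\to A_x$ be a $p$-isogeny. The ring $\cO\otimes\Z_p$ is a product of matrix algebras over $\Z_p$. So the $\cO$-module $\mathrm{Lie}(A_x)$ is determined by the dimensions of the corresponding factors of $A_x[p^\infty]$, and these are invariant under isogeny. Thus $A_x$ satisfies the determinant condition of $S$. With the level structure transported from $A_y$, it defines a point of $S$. Therefore $f$ is a point of the scheme $I_n(S)$ of $p$-isogenies of the moduli space $S$.

A polarized abelian variety with $\cO$-action has finitely many automorphisms, and it underlies only finitely many points of $S'$. Hence $\cR_n\cap(S'\times S)$ is the image of a scheme quasi-finite over $I_n(S)$. Theorem \ref{fcw}(i), applied to $S$, shows that it has dimension at most $\dim S$. By symmetry it also has dimension at most $\dim S'$. This proves (ii) and the inequality in (iii).

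Finally, take $S=S'=\cX_k$. The same theorem shows that the non-ordinary part of $\cR_n\cap(S\times S)$ has dimension less than $d$. On the ordinary part, both projections have finite fibres. This proves (iii).
\end{proof}

\section{The Hecke algebra of the Levi subgroup}\label{s:action}

\begin{theorem}\label{action}
Let $p$ be split and let $\ell\neq p$. The action of $\cH(G)$ on $\IH^i$ extends along $\mathsf S$ to an action of $\cH(M)$. The geometric Frobenius acts as an element of $\cH(M)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lisse}, Section \ref{s:small} applies to $Y=\cX^*_k$ and $P=P_\xi$. Let $c\in Z^\ord$. For generic $y$, write its fibre over $y$ as $\sum_f c(f)\,[f]$, and put
$$u_c(x,y)=\sum_{a(f)=y,\ b(f)=x}c(f)\,f^*\ :\ \cV_{\xi,x}\longrightarrow\cV_{\xi,y}.$$
This is a generic matrix on the closure of the image of $c$. That closure is small, by Lemma \ref{closure} and Proposition \ref{bounded}. By Proposition \ref{unique}, the matrix comes from a unique correspondence of $P_\xi$, which acts on $\IH^i$. Composites of bounded sets are bounded, hence small. So the same proposition shows that composition of these correspondences is given by composition of isogenies. Since $\cH^+(M)$ is commutative, the order of composition does not matter, and $\bar h$ defines an action of $\cH^+(M)$ on $\IH^i$.

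The geometric Frobenius is induced by the canonical map $\Fr^*P_\xi\to P_\xi$. This is a correspondence supported on the graph of the Frobenius endomorphism of $\cX^*_k$. At each level of the tower at $\ell$, the Frobenius endomorphism sends $A$ to $A^{(p)}$ and transports the level structure along $A\to A^{(p)}$. So the generic matrix of this correspondence is that of the cycle of Frobenius isogenies. By uniqueness and Theorem \ref{fcw}(iii), Frobenius acts as an element of $\cH^+(M)$.

We now show that $\mathsf S\phi$ acts as the Hecke operator $\phi$, for $\phi\in\cH^+(G)$. In characteristic zero, this operator is induced by a correspondence $u$ of $P_\xi$ supported on the closure of the image of $h(\phi)$. Nearby cycles and Proposition \ref{nearby} turn $u$ into a correspondence $\mathrm{sp}(u)$ of $P_\xi$ on $\cX_k^*$. Specialization of correspondences commutes with proper pushforward and with restriction to open subsets \cite[\S1.3]{Var}. In particular, $u$ and $\mathrm{sp}(u)$ have the same action on $\IH^i$. The support of $\mathrm{sp}(u)$ is bounded by Lemma \ref{closure}, so it suffices to compute its generic matrix.

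Let $C$ be the closure in $I_n$ of a component of $h(\phi)$. The generic points of $\cX\otimes\F_p$ are ordinary, and their local rings in $\cX$ are discrete valuation rings. So $a:C\to\cX$ is finite and flat over an open neighbourhood of these points. Over this neighbourhood, the contribution of $C$ to $u$ is the pushforward of the generic fibre of
$$b^*\cV_\xi\xrightarrow{\ f^*\ }a^*\cV_\xi\longrightarrow a^!\cV_\xi ,$$
where the second map is adjoint to the trace. This correspondence is defined over $\Z_p$, the sheaf $\cV_\xi$ is lisse and $\cX$ is smooth. Its specialization is therefore its restriction to the special fibre. The trace commutes with base change, and it counts each point of a fibre with its length. Hence the generic matrix of $\mathrm{sp}(u)$ is that of the specialized cycle. By Theorem \ref{fcw}(ii), this cycle is $\bar h(\mathsf S\phi)$, as required.

Finally, let $z$ be the characteristic function of $p\,G(\Z_p)$. It acts invertibly on $\IH^i$. We have $\cH(G)=\cH^+(G)[z^{-1}]$ and $\cH(M)=\cH^+(M)[(\mathsf Sz)^{-1}]$, so the action extends to $\cH(M)$.
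\end{proof}

\begin{remark}
Actions of larger algebras of correspondences modulo $p$ were introduced by Xiao and Zhu \cite{XZ}, and related actions come from Igusa stacks \cite{DHKZ,CHZ}. We do not use these constructions.
\end{remark}

Let $\hat T$ be the maximal torus of the dual group $\hat G$, and let $W_M\subset W$ be the Weyl groups of $M$ and $G$. We view $\mu$ as a character of $\hat T$, so that $W_M$ is its stabilizer. For $t\in\hat T(\C)$, let $W_t$ be the stabilizer of $t$ in $W$. We call $t$ \emph{regular} if $W_t$ is trivial. Put
$$n(t)=\max_{\nu\in W\mu}\ \#\bigl\{\alpha\text{ root of }\hat G\ :\ \alpha(t)=1,\ \langle\nu,\alpha^\vee\rangle=1\bigr\}.$$
Let $\IH^i[t]$ be the eigenspace of $\cH(G)$ with Satake parameter $t$. By \eqref{zucker}, $\IH^i$ is the direct sum of these eigenspaces.

\begin{theorem}\label{jordan}
Let $p$ be split and let $\ell\neq p$. The Jordan blocks of Frobenius on $\IH^i[t]$ have size at most $\#W_t$. In particular, Frobenius is semisimple on $\IH^i[t]$ if $t$ is regular. If $G$ has connected centre, as in type A and in the Siegel case, the blocks have size at most $1+n(t)$.
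\end{theorem}

\begin{proof}
The Satake isomorphisms identify $\mathsf S\otimes\C$ with the inclusion $\C[\hat T]^W\subset\C[\hat T]^{W_M}$, after a translation by an element of the centre of $\hat M$. Let $\mathfrak m$ be the maximal ideal of $\C[\hat T]^W$ defined by $t$. By Theorem \ref{action}, $\IH^i[t]$ is a module over the finite algebra
$$\mathsf A_t=\C[\hat T]^{W_M}/\mathfrak m\,\C[\hat T]^{W_M},$$
and Frobenius acts as an element of $\mathsf A_t$. So it is enough to bound the order of nilpotence of the elements of the radical of $\mathsf A_t$.

Let $t'\in Wt$, and let $\hat{\mathsf O}$ be the completed local ring of $\hat T$ at $t'$. The local factor of $\mathsf A_t$ at the image of $t'$ is the quotient of $\hat{\mathsf O}^{W_{t'}\cap W_M}$ by the maximal ideal of $\hat{\mathsf O}^{W_{t'}}$. An element $r$ of $\hat{\mathsf O}^{W_{t'}\cap W_M}$ that vanishes at $t'$ is a root of the polynomial $\prod_{w\in W_{t'}}(T-wr)$. The non-leading coefficients of this polynomial lie in that maximal ideal. So $r^{\#W_t}=0$ in the local factor, which proves the first bound.

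Suppose that $G$ has connected centre. Then $\hat G$ has simply connected derived group, and by a theorem of Steinberg $W_{t'}$ is the Weyl group of the root system $\{\alpha:\alpha(t')=1\}$. The group $W_{t'}\cap W_M$ is its parabolic subgroup fixing $\mu$. The logarithm identifies $\hat{\mathsf O}$, equivariantly, with a completed symmetric algebra. So the local factor is the ring of $(W_{t'}\cap W_M)$-invariants in the coinvariant algebra of $W_{t'}$. By Chevalley's theorem it is graded, and its top degree is the number of reflections of $W_{t'}$ that do not fix $\mu$. Since $\mu$ is minuscule, this number is at most $n(t)$.
\end{proof}

\section{Regularity of Satake parameters}\label{s:reg}

The kernel of the similitude character of $G$ is $G_1=\mathrm{Res}_{F_0/\Q}H$. Here $H$ is an inner form of a unitary group in $n$ variables for $F/F_0$ in type A, and an inner form of $\mathrm{Sp}_{2n}$ in type C. Let $\mathrm{std}$ be the standard representation of $\hat H$. Its dimension $m$ is $n$ or $2n+1$ respectively. Fix an auxiliary prime $\ell_0$ and an isomorphism $\C\simeq\Qb_{\ell_0}$.

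\begin{theorem}[Arthur, Shin]\label{galois}
Let $\pi_1$ be a discrete automorphic representation of $H(\A_{F_0})$ which has the infinitesimal character of an algebraic representation. There is a continuous representation $\rho:\Gal(\Qb/F)\to\GL_m(\Qb_{\ell_0})$, unramified almost everywhere, with the following properties.
\begin{enumerate}
\item For almost all places $v$ of $F$ of degree one over $F_0$, the eigenvalues of $\rho(\mathrm{Frob}_v)$ are, up to a common scalar, those of the Satake parameter of $\pi_1$ in $\mathrm{std}$.
\item It is Hodge--Tate above $\ell_0$, with $m$ distinct weights for each embedding $F\to\Qb_{\ell_0}$.
\item If $H=\mathrm{Sp}_{2n}$ over $\Q$ and $\pi_1$ is unramified at all finite places, then $\rho$ is unramified outside $\ell_0$ and crystalline at $\ell_0$.
\end{enumerate}
\end{theorem}

Assertions (i) and (ii) are contained in \cite[th.~3.2.7]{Shin}. For these groups, a regular infinitesimal character stays regular in the standard representation, as that theorem requires. For (iii) see \cite{Art} and \cite[\S8.2]{CL}. These references assume the twisted weighted fundamental lemma, which is supplied by the recent preprint of Halleck-Dub\'e \cite{HD}. Theorem \ref{jordan} does not depend on it.

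\begin{proposition}\label{regular}
There is a finite Galois extension $L/\Q$ containing $F$ with the following property. For all primes $p$ that split completely in $L$, outside a set of density zero, the parameter $t_p(\pi)$ is regular for every $\pi\in\Pi(K,\xi)$. If $G=\GSp_{2g}$ and $K=\GSp_{2g}(\hat\Z)$, one can take $L=\Q$.
\end{proposition}

\begin{proof}
Let $\pi\in\Pi$. Restrict the automorphic forms of $\pi$ to $G_1(\A)$. They remain square integrable, so we obtain a discrete automorphic representation $\pi_1$ of $G_1(\A)$ whose local components occur in those of $\pi$. It has the infinitesimal character of $\xi^\vee$. For almost all $p$, its Satake parameter is the image of $t_p(\pi)$. Let $\rho_\pi$ be given by Theorem \ref{galois}.

For split $p$, the group $W$ is the product of the Weyl groups of $H$ at the places of $F_0$ above $p$. Each factor permutes the weights of $\mathrm{std}$ faithfully. So, apart from finitely many $p$, the parameter $t_p(\pi)$ is regular as soon as $\rho_\pi(\mathrm{Frob}_v)$ has $m$ distinct eigenvalues for every $v\mid p$.

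Let $\Gamma$ be the Zariski closure of the image of $\rho=\bigoplus_{\pi\in\Pi}\mathrm{Ind}_F^\Q\rho_\pi$. Let $L$ be the compositum of the Galois closure of $F$ and of the field cut out by $\Gamma/\Gamma^\circ$. The image of $\Gal(\Qb/L)$ is Zariski dense in $\Gamma^\circ$. On this subgroup, $\rho$ is the sum of the conjugates $\rho_\pi^\tau$, indexed by $\pi\in\Pi$ and by the embeddings $\tau:F\to L$.

The group $\Gamma^\circ$ contains the Hodge--Tate cocharacters after extension of scalars \cite{Sen}. So, by Theorem \ref{galois}(ii), the discriminant of the characteristic polynomial on $\rho_\pi^\tau$ is a nonzero function on $\Gamma^\circ$. Since $\Gamma^\circ$ is irreducible, the product $\Delta$ of these discriminants is nonzero. Its zero set has Haar measure zero in the image of $\Gal(\Qb/L)$. By Chebotarev's theorem \cite{Ser}, the places of $L$ whose Frobenius lies in this zero set have density zero. This proves the first assertion.

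In the Siegel case of level one, we can take each $\pi_1$ unramified everywhere. By Theorem \ref{galois}(iii), $\rho$ is then unramified outside $\ell_0$ and crystalline at $\ell_0$. A faithful representation of $\Gamma/\Gamma^\circ$ is a subquotient of a tensor construction on $\rho$, so it has the same two properties. A crystalline representation with finite image is unramified. So $L$ is unramified at every prime, and $L=\Q$ by Minkowski's theorem.
\end{proof}

\section{Semisimplicity of Frobenius}

We can now prove the main result.

\begin{theorem}\label{main}
Let $X$ be a PEL Shimura variety of type A or C. Fix a level $K$ and an irreducible algebraic representation $\xi$. There are a finite Galois extension $L/\Q$ and a set $\mathcal P$ of split primes with the following properties.
\begin{enumerate}
\item The set $\mathcal P$ consists of the primes that split completely in $L$, with a set of density zero removed.
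\item For every $p\in\mathcal P$, every place of $E$ above $p$, every $\ell\neq p$ and every $i$, Frobenius acts semisimply on $\IH^i_K$.
\end{enumerate}
For the moduli space $\mathcal A_g$ of principally polarized abelian varieties, and for all $g$ and $\xi$, the set $\mathcal P$ can be taken of density one.
\end{theorem}

\begin{proof}
Take $L$ as in Proposition \ref{regular}. Let $\mathcal P$ be the set of split primes that split completely in $L$ and at which $t_p(\pi)$ is regular for all $\pi\in\Pi(K,\xi)$. It satisfies (i), and it does not depend on $\ell$. For $p\in\mathcal P$, the space $\IH^i_K$ is stable under Frobenius. By \eqref{zucker} it lies in a sum of eigenspaces $\IH^i[t]$ with $t$ regular. Theorem \ref{jordan} gives (ii). For $\mathcal A_g$, take $N=4$ and $K=\GSp_{2g}(\hat\Z)$, so that $L=\Q$.
\end{proof}

Equivalently, over $L$ the conjecture holds at a set of places of density one.

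\begin{corollary}\label{proper}
Suppose that $X$ is proper. Let $A^r$ be the $r$-th fibre power of the universal abelian scheme over $\cX$, with $r\geq0$. For a set of primes $p$ of positive density, Frobenius acts semisimply on $\HH^\bullet(A^r\otimes\bar\F_p,\Q_\ell)$ for every $\ell\neq p$, and on $\HH^\bullet_{\mathrm{cris}}(\cX_{\F_p}/\Z_p)\otimes\Q$.
\end{corollary}

\begin{proof}
Multiplication by $2$ on the fibres splits the Leray spectral sequence of $A^r\to\cX$, compatibly with Frobenius. So $\HH^\bullet(A^r)$ is a direct sum of spaces $\HH^\bullet(\cX_k,\cV_\xi)$, for finitely many $\xi$ that do not depend on $\ell$. Apply Theorem \ref{main} to these, and take the compositum of the fields $L$.

For crystalline cohomology, send $c\in Z^\ord$ to the closure of the cycle $(b,a)_*c$ in $\cX_{\F_p}\times\cX_{\F_p}$. The composite of two such Chow correspondences is represented by a class in $\mathrm{CH}_d(R)$, for some bounded $R$. Since $R$ is small, this class is determined by its multiplicities over the generic points of $\cX_{\F_p}$. There the two cycles are finite and flat, so the multiplicities are lengths of fibre products. Thus composition agrees with the product of $Z^\ord$, and $\cH^+(M)$ acts on crystalline cohomology. Frobenius acts as one of its elements.

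By Theorem \ref{fcw}, the cycle attached to $\mathsf S\phi$ is the specialization of the Hecke correspondence $\phi$. The comparison with de Rham cohomology is compatible with cycle classes \cite{GM}. So the action extends to $\cH(M)$, and $\cH(G)$ acts semisimply, through the characters that appear in \eqref{zucker} for trivial $\xi$. For $p\in\mathcal P$ the corresponding algebras $\mathsf A_t$ are reduced, so Frobenius is semisimple.
\end{proof}

The theorem also constrains the global Galois action, for every $\ell$. Call a representation strongly irreducible if its restriction to every open subgroup is irreducible.

\begin{corollary}
Let $E'/E$ be a finite extension and let $\ell$ be any prime. No subquotient of the $\Gal(\Qb/E')$-module $\IH^i$ is a nonsplit extension of a strongly irreducible representation by itself.
\end{corollary}

\begin{proof}
Suppose that such an extension of $\sigma$ by $\sigma$ occurs. Let $\Gamma$ be the Zariski closure of the Galois image on it. Enlarging $E'$ does not split the extension, so we may assume that $E'\supset L$ and that $\Gamma$ is connected. By Theorem \ref{main} and Chebotarev's theorem, the semisimple elements are dense in $\Gamma$.

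The unipotent radical $U$ of $\Gamma$ is a nonzero $\Gamma/U$-submodule of $\End(\sigma)$. The centre of $\Gamma/U$ acts trivially on it, so zero is one of its weights. Hence the centralizer of a maximal torus $T$ of $\Gamma$ has dimension greater than $\dim T$. The union of the conjugates of $T$ is therefore not dense, a contradiction.
\end{proof}

\begin{remark}\label{limits}
Theorem \ref{jordan} applies at every split prime, but it gives semisimplicity only at regular parameters. For modular forms of weight greater than two, the remaining case is the open problem considered in \cite{CE}. The field $L$ cannot in general be removed from Proposition \ref{regular}. For example, the symmetric cube of a modular form with complex multiplication has a non-regular parameter at almost all inert primes. We have not treated the primes that do not split in $F$.
\end{remark}

\end{document}
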